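# Weak solutions of the Navier–Stokes equations have three integrable derivatives

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every local weak solution $u\in L^2_tH^1_x$ of the Navier–Stokes equations, in every dimension, satisfies $\nabla^3u\in L^1_{\rm loc}$ and $\nabla^2u\in L^{4/3}_{\rm loc}$ in space-time. No energy inequality and no information on the pressure are used. This reaches the endpoint left open by Constantin, Lions, Choi–Vasseur and Vasseur–Yang. For dissipation $(-\Delta)^s$ with any $0<s<1$, the same method gives $4s-1$ derivatives in $L^1$. For suitable weak solutions in three dimensions we prove the endpoint bound $\nabla^nu\in L^{4/(n+1)}_{\rm loc}$ for all $n\ge 1$. Finally, we show that Leray–Hopf solutions are eventually smooth in every dimension and for arbitrarily weak dissipation.

## 1. Introduction

We study
$$\partial_tu+u\cdot\nabla u+\nabla\mathsf p+(-\Delta)^su=f,\qquad \operatorname{div}u=0\tag{1.1}$$
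in dimension $d\ge2$. Write $\Lambda=(-\Delta)^{1/2}$ and $Q_r=B_r\times(-r^2,0)$. The energy controls $\iint|\Lambda^su|^2$. The integral $\iint|\nabla^nu|^p$ has the same scaling exactly when
$$p=\frac{6s-2}{n+2s-1},\qquad\text{which is }\ p=\frac4{n+1}\ \text{ for }s=1.\tag{1.2}$$
The question is whether the energy controls these integrals too.

### Previous results

Let $d=3$ and $s=1$. Linear theory gives $\nabla^2u\in L^{5/4}$.

* Constantin [C] constructed solutions with $\nabla^2u\in L^q$ for all $q<4/3$. Lions [L] obtained the weak space $L^{4/3,\infty}$.
* Vasseur [V] proved local bounds for $\nabla^nu$ in $L^q$, $q<4/(n+1)$, for smooth solutions. Choi and Vasseur [CV] reached $L^{4/(n+1),\infty}$. They also constructed weak solutions whose derivatives of order strictly less than three are locally integrable.
* Vasseur and Yang [VY] proved $\nabla^2u\in L^{4/3,q}_{\rm loc}$ for every $q>4/3$ for suitable weak solutions, and similar Lorentz bounds for higher derivatives of the vorticity of smooth solutions. They note that their method misses the endpoint.

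To my knowledge these are the best bounds on this scale. See [Y2] for weak trace and mixed-norm estimates, and [WWWZ] for a 2026 account.

For $d=3$ and $3/4<s<1$, Kwon and Ożański [KO] proved $\nabla^nu\in L^{p,\infty}_{\rm loc}$ for suitable weak solutions, with $n=1,2$ and $p$ as in (1.2). Their method, like that of [V, CV, VY], uses $\varepsilon$-regularity. It therefore needs the local energy inequality, whose cubic term is not controlled by the energy if $s<3/4$ or $d\ge5$.

### New results

The main theorem concerns the classical equations.

**Theorem 1.** *Let $d\ge2$, $s=1$ and $f\in L^1(-16,0;B^1_{1,1}(\mathbb R^d))$. Let $u\in L^2(-16,0;H^1(B_4))$ be divergence free and satisfy (1.1) against divergence-free test fields in $C_c^\infty(Q_4)$. Then its distributional derivatives satisfy*
$$\int_{Q_1}\Big(|\nabla^3u|+|\nabla^2u|^{4/3}\Big)\le C_d\Big(1+\|u\|^2_{L^2_tH^1_x(Q_4)}+\|f\|_{L^1_tB^1_{1,1}}\Big).$$

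This applies to every Leray–Hopf solution, suitable or not, on $\mathbb R^d$, on $\mathbb T^d$, or in the interior of any domain. It also applies to stationary $H^1$ solutions. Since smooth forces are allowed, it holds up to the singular time in the recent forced blow-up constructions (see [LR]).

From now on $f=0$, except in Section 5. A *weak solution on $\mathbb R^d\times(0,T)$* is a weakly continuous, divergence-free $u\in L^\infty_tL^2_x\cap L^2_t\dot H^s_x$ satisfying
$$\partial_tu+\Lambda^{2s}u+\mathbb P\operatorname{div}(u\otimes u)=0,$$
where $\mathbb P$ is the Leray projection. We put $u_0=u(0)$.

**Theorem 2.** *Let $d\ge2$, $0<s\le1$, $T<\infty$, and let $u$ be a weak solution on $\mathbb R^d\times(0,T)$.*

*(a) With $C=C(d,s)$,*
$$\int_0^T\|u\|_{\dot B^{4s-1}_{1,1}}\,dt\le C\Big(\|u_0\|_{\dot B^{2s-1}_{1,1}}+\int_0^T\|\Lambda^su\|_2^2\,dt\Big).$$

*(b) Let $1/3<s<1$, $s\le\sigma\le4s-1$ and $p=\frac{6s-2}{\sigma+2s-1}$. Let $D^\sigma$ denote $\Lambda^\sigma$, or $\nabla^\sigma$ if $\sigma$ is an integer. With no further assumption on $u_0$, for all $t_0,R>0$,*
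$$\int_{t_0}^T\!\int_{B_R}|D^\sigma u|^p\le C(d,s,\sigma,t_0,T,R)\Big(1+\int_0^T\|u\|_{H^s}^2\,dt\Big).$$

Thus the estimates of [KO] hold in strong $L^p$, in all dimensions and without suitability. They hold for $s\ge1/2$ when $n=1$, and for $s\ge3/4$ when $n=2$.

For $n\ge4$ the exponent $4/(n+1)$ is below $1$. The derivatives in the next theorem are taken pointwise on the regular set, which has full measure [CKN].

**Theorem 3.** *Let $d=3$, $s=1$, and let $u\in L^\infty_tL^2_x\cap L^2_t\dot H^1_x$ be a suitable weak solution on $\mathbb R^3\times(0,\infty)$. There is a function $\Phi\ge0$ with $\iint\Phi^4\le C\iint|\nabla u|^2$ such that, for all $n\ge1$,*
$$|\nabla^nu(x,t)|\le C_n\big(t^{-1/2}+\Phi(x,t)\big)^{n+1}\quad\text{a.e.}$$
*In particular $\nabla^nu\in L^{4/(n+1)}_{\rm loc}$.*

The last result also removes the restrictions on $s$ and $d$. A *Leray–Hopf solution* is a weak solution satisfying
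$$\|u(t)\|_2^2+2\int_\tau^t\|\Lambda^su\|_2^2\le\|u(\tau)\|_2^2$$
for $\tau=0$ and a.e. $\tau>0$, and all $t>\tau$.

In three dimensions, eventual smoothness is due to Leray [Le] for $s=1$ and to Jiu and Wang [JW] for $s>5/6$. Colombo and Haffter [CH] treated $3/4<s\le5/6$, using partial regularity of suitable solutions. I know of no such result for $s\le3/4$ or for $d\ge5$.

**Theorem 4.** *Let $d\ge2$ and $0<s<(d+2)/4$. Every global Leray–Hopf solution on $\mathbb R^d$ or $\mathbb T^d$ is smooth for*
$$t>C(d,s)\,\|u_0\|_2^{4s/(d+2-4s)}.$$

The exponents in Theorems 1–3 are those dictated by scaling. Going beyond them would improve the Caffarelli–Kohn–Nirenberg dimension bound. Indeed, by [GKT], if a suitable weak solution in three dimensions has $\nabla^2u\in L^q_{\rm loc}$ with $4/3<q\le5/3$, then its singular set has dimension at most $5-3q<1$.

### Method

At each point and each scale we subtract an affine approximation from $u$, and look at the Fourier transform of the remainder on an annulus. Along the flow of $u$, this object obeys Kelvin's linear equation for a wave in a linear flow, with an error that is quadratic in the remainder. This is a second-order version of the commutator identity of Constantin, E and Titi [CET]. The error is summable over scales in $L^1$, because it is controlled by Dorronsoro's square function [D].

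For $s<1$ this suffices. For $s=1$ the stretching term diverges logarithmically. We remove the divergence by truncating at local Reynolds number one (Lemma 3.1).

## 2. The local spectrum

Fix a smooth radial nonincreasing function $\chi$, equal to $1$ on $B_{1.1}$ and supported in $B_{1.9}$. Throughout, $\lambda=2^j$. Let $P_{\le j}$ have symbol $\chi(\cdot/\lambda)$, and put
$$P_j=P_{\le j}-P_{\le j-1},\qquad \tilde P_j=P_{j-1}+P_j+P_{j+1}.$$
We use the norms
$$\|g\|_{\dot B^\sigma_{1,1}}=\sum_{j\in\mathbb Z}\lambda^\sigma\|P_jg\|_1,\qquad \|g\|_{B^1_{1,1}}=\|g\|_1+\sum_{j\ge0}\lambda\|P_jg\|_1 .$$

Let $\mathcal A=\{1/2<|\xi|<2\}$. For $k\in\mathbb N$, let $H^{-k}$ be the Hilbert space of vector-valued distributions on $\mathcal A$ with norm
$$\|F\|_{-k}=\sup\{|\langle F,\psi\rangle|:\psi\in C_c^\infty(\mathcal A),\ \|\psi\|_{H^k}\le1\}.$$
Multiplication by a function smooth on $\overline{\mathcal A}$ is bounded on $H^{-k}$, and $\nabla_\xi:H^{-k}\to H^{-k-1}$ is bounded. We fix
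$$m=d+6,\qquad w_j(z)=\lambda^d(1+\lambda|z|)^{-m}.$$

**Lemma 2.1.** $\|F\|_{-m-1}^2\lesssim\|F\|_{-m}\|F\|_{-m-2}$.

*Proof.* Take a smooth compactly supported vector field pointing strictly out of $\mathcal A$ on $\partial\mathcal A$. Let $\psi\in C_c^\infty(\mathcal A)$ and $0<\eta\le1$. The composition of $\psi$ with the time-$\eta$ flow of this field is supported in $\mathcal A$, at distance at least $c\eta$ from $\partial\mathcal A$. Mollifying it at scale $c\eta/2$ gives $\psi_\eta\in C_c^\infty(\mathcal A)$ with
$$\|\psi-\psi_\eta\|_{H^m}\lesssim\eta\|\psi\|_{H^{m+1}},\qquad\|\psi_\eta\|_{H^{m+2}}\lesssim\eta^{-1}\|\psi\|_{H^{m+1}}.$$
Hence $\|F\|_{-m-1}\lesssim\eta\|F\|_{-m}+\eta^{-1}\|F\|_{-m-2}$. Take $\eta^2=\|F\|_{-m-2}/\|F\|_{-m}$. ∎

For a tempered distribution $g$ and $x\in\mathbb R^d$, let $S_jg(x)$ be the restriction to $\mathcal A$ of the Fourier transform of $y\mapsto g(x+y/\lambda)$. That is,
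$$\langle S_jg(x),\psi\rangle=\int g(x+y/\lambda)\cdot\hat\psi(y)\,dy,\qquad\psi\in C_c^\infty(\mathcal A).$$
The operator $S_j$ annihilates polynomials, and $S_j=S_j\tilde P_j$. Also $\nabla_xS_jg=i\lambda\xi\, S_jg$, and $S_j(a(D)g)=a(\lambda\xi)S_jg$ for Fourier multipliers $a(D)$.

Since $|\hat\psi(y)|\lesssim\|\psi\|_{H^m}(1+|y|)^{-m}$, we have
$$\|S_jg\|_{-m}\lesssim w_j*|g|.\tag{2.1}$$
Let $a$ be homogeneous of degree $\sigma$ and smooth away from $0$. Testing with $a(\xi)(\chi(\xi)-\chi(2\xi))\in C_c^\infty(\mathcal A)$ gives
$$|a(D)P_jg|\lesssim\lambda^\sigma\|S_jg\|_{-m-2}.\tag{2.2}$$
In particular,
$$\|S_jg\|_{-m}\lesssim w_j*|\tilde P_jg|,\qquad|\tilde P_jg|\lesssim\sum_{|k-j|\le1}\|S_kg\|_{-m-2}.\tag{2.3}$$
All these inequalities are pointwise in $x$.

Now let $u\in L^2(\mathbb R^d)$ be divergence free. Let $A_j=\nabla P_{\le j}u$ be the Jacobian matrix, which is trace free. For fixed $j$ and $x$, put
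$$\ell(z)=u(x)+A_j(x)(z-x),\qquad\rho=u-\ell,\qquad q_j(x)=\int|\rho(z)|^2\,w_j(x-z)\,dz.$$
Since $S_ju(x)=S_j\rho(x)$, (2.1) and Cauchy–Schwarz give
$$\|S_ju\|_{-m}^2\lesssim q_j.\tag{2.4}$$
Let $M=\sup_j|A_j|$. By the maximal theorem, $\|M\|_2\lesssim\|\nabla u\|_2$.

**Lemma 2.2.** *For $0<s\le1$,*
$$\sum_{j\in\mathbb Z}\lambda^{2s}\int q_j\,dx\lesssim\|\Lambda^su\|_2^2.$$
*For $0<s<1$, also $\sum_{j\in\mathbb Z}\lambda^{2s-2}\|A_j\|_2^2\lesssim\|\Lambda^su\|_2^2$.*

*Proof.* By Plancherel's theorem in $x$,
$$\int q_j\,dx=c\iint\Big|e^{iy\cdot\xi/\lambda}-1-i\frac{y\cdot\xi}\lambda\chi(\xi/\lambda)\Big|^2\frac{|\hat u(\xi)|^2}{(1+|y|)^m}\,dy\,d\xi .$$
The first factor is $O\big((1+|y|)^4\min(1,|\xi|/\lambda)^4\big)$, and $m>d+4$. Moreover $\sum_j\lambda^{2s}\min(1,|\xi|/\lambda)^4\lesssim|\xi|^{2s}$. This proves the first claim. The second follows from $|\xi|^2\sum_{\lambda\ge|\xi|/2}\lambda^{2s-2}\lesssim|\xi|^{2s}$. ∎

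Let $\Pi(\xi)=I-\xi\otimes\xi/|\xi|^2$, and define
$$L_AF=\Pi\big((A^T\xi)\cdot\nabla_\xi F-AF\big).$$
Then $\|L_AF\|_{-m-2}\lesssim|A|\,\|F\|_{-m-1}$.

**Lemma 2.3.** *For a.e. $x$,*
$$\big\|\Pi S_j\operatorname{div}(u\otimes u)-u\cdot\nabla_xS_ju+L_{A_j}S_ju\big\|_{-m}\lesssim\lambda q_j.$$

*Proof.* Fix $x$ and write $A=A_j(x)$. We have
$$u\otimes u=\ell\otimes u+u\otimes\ell-\ell\otimes\ell+\rho\otimes\rho,$$
and both $u$ and $\ell$ are divergence free. So, as distributions in $z$,
$$\operatorname{div}(u\otimes u)=u(x)\cdot\nabla u+A(z-x)\cdot\nabla u+Au-\ell\cdot\nabla\ell+\operatorname{div}(\rho\otimes\rho).$$
Apply $S_j$ and evaluate at $x$.

* The first term gives $u(x)\cdot\nabla_xS_ju$, which is fixed by $\Pi$.
* The second gives $-(A^T\xi)\cdot\nabla_\xi S_ju$, because $\operatorname{tr}A=0$.
* The third gives $AS_ju$.
* The fourth is a polynomial and gives $0$.
* The last has norm $O(\lambda q_j(x))$, by (2.1).

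Multiplying by $\Pi$ proves the lemma. ∎

## 3. A transport inequality

On $H^{-m-2}$ we use the norm
$$\|F\|_*^2=\int_0^\infty\|e^{-\tau|\xi|^{2s}}F\|^2_{-m-2}\,d\tau .$$
Multiplication by $e^{-\tau|\xi|^{2s}}$ has operator norm $O((1+\tau)^{m+2}e^{-\tau/4})$, and has a uniformly bounded inverse for $\tau\le1$. So $\|\cdot\|_*$ is an equivalent Hilbert norm. Integrating a derivative in $\tau$ gives
$$2\operatorname{Re}(|\xi|^{2s}F,F)_*=\|F\|_{-m-2}^2\gtrsim\|F\|_*^2.\tag{3.1}$$

Let $u$ now depend on time, and write $D_t=\partial_t+u\cdot\nabla_x$.

**Lemma 3.1.** *On a space-time cylinder, let $F$ be an $H^{-m}$-valued function of class $W^{1,1}_tC^1_x$ satisfying*
$$D_tF+\lambda^{2s}|\xi|^{2s}F=L_{A_j}F+R.\tag{3.2}$$
*Put $V=\|F\|_*$ and $W=\|F\|_{-m}$, so that $V\lesssim W$. Then, almost everywhere,*
$$D_tV+c\lambda^{2s}V\le C\big(|A_j|V^{1/2}W^{1/2}+\|R\|_*\big).\tag{3.3}$$
*If $s=1$ and $0<\varepsilon<1$, then $H=\lambda\min(V,\lambda)$ satisfies*
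$$D_tH+c\lambda^3V\le C\varepsilon\lambda^3W+C\big(\lambda^2W^2+\lambda\|R\|_*+b_j\big),\tag{3.4}$$
*where $b_j=(\lambda M)^{4/3}\mathbf 1_{\{M>\varepsilon\lambda^2\}}$. The constants $c,C>0$ do not depend on $j$ or $\varepsilon$. Moreover,*
$$\sum_{j\in\mathbb Z}b_j\lesssim\varepsilon^{-2/3}M^2.\tag{3.5}$$

*Proof.* The function $V$ is in $W^{1,1}_{\rm loc}$, so its derivatives vanish a.e. on each of its level sets. Where $V>0$ we have $D_tV=\operatorname{Re}(D_tF,F)_*/V$. Thus (3.3) follows from (3.1), the bound on $L_A$, and Lemma 2.1.

Let $s=1$. On $\{V\ge\lambda\}$ we have $D_tH=0$ a.e., and $\lambda^3V\le\lambda^2V^2\lesssim\lambda^2W^2$. So (3.4) holds there.

On $\{V<\lambda\}$ we multiply (3.3) by $\lambda$. If $M\le\varepsilon\lambda^2$, then $\lambda|A_j|V^{1/2}W^{1/2}\lesssim\varepsilon\lambda^3W$. Otherwise $V<\lambda$ and Young's inequality give
$$\lambda|A_j|V^{1/2}W^{1/2}\le(\lambda M)(\lambda W)^{1/2}\le(\lambda M)^{4/3}+\lambda^2W^2.$$
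This proves (3.4). Finally, (3.5) is a geometric sum over $\lambda<(M/\varepsilon)^{1/2}$. ∎

The term $C\varepsilon\lambda^3W$ will be absorbed using the next lemma.

**Lemma 3.2.** *Suppose that $0\le a_j\le C8^{|j|}$, $\beta_j\ge0$, and*
$$a_j\le\tfrac1{66}(a_{j-1}+a_j+a_{j+1})+\beta_j\qquad(j\in\mathbb Z).$$
*Then $\sum a_j\le2\sum\beta_j$.*

*Proof.* Let $\gamma_j=\min(1,16^{J-|j|})$. Then $\sum\gamma_ja_j<\infty$ and $\gamma_{j\pm1}\le16\gamma_j$. Hence $\sum\gamma_ja_j\le\frac12\sum\gamma_ja_j+\sum\beta_j$. Let $J\to\infty$. ∎

## 4. Proof of Theorem 2

Take $F=S_ju$, and write $V_j,W_j,H_j$ for the quantities in Lemma 3.1. By the equation and Lemma 2.3, (3.2) holds with $\|R\|_*\lesssim\lambda q_j$. By (2.4) and (3.3),
$$\lambda^{2s-1}D_tV_j+c\lambda^{4s-1}V_j\le C\big(\lambda^{2s-2}|A_j|^2+\lambda^{2s}q_j\big).\tag{4.1}$$

**(a)** We may assume that the right-hand side of the estimate is finite. Put
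$$a_j=\lambda^{4s-1}\int_0^T\!\!\int V_j.$$
By (2.2), it suffices to bound $\sum a_j$.

Integrate (4.1) against $\chi(x/L)$ and let $L\to\infty$. The transport term disappears, because $\operatorname{div}u=0$ and $|u|V_j\in L^1$. Using (2.3) at $t=0$, we obtain
$$a_j\lesssim\lambda^{2s-1}\|\tilde P_ju_0\|_1+\iint\big(\lambda^{2s-2}|A_j|^2+\lambda^{2s}q_j\big).\tag{4.2}$$
If $s<1$, sum over $j$ and apply Lemma 2.2.

If $s=1$, (4.2) shows that $\sup_ja_j<\infty$. Integrate (3.4) in the same way. By (2.3), $\lambda^3\iint W_j\lesssim a_{j-1}+a_j+a_{j+1}$. Therefore
$$a_j\le C\varepsilon(a_{j-1}+a_j+a_{j+1})+C\lambda\|\tilde P_ju_0\|_1+C\iint(\lambda^2q_j+b_j).$$
Fix $\varepsilon$ with $C\varepsilon\le1/66$. Lemma 3.2, Lemma 2.2 and (3.5) give (a).

**(b)** Let $K=1+\int_0^T\|u\|_{H^s}^2$ and $O=B_{R+1}\times(t_0,T)$. Integrate (4.1) against a smooth cutoff $\Theta\ge0$ that equals $1$ on $O$, has bounded support, and vanishes near $t=0$. By (2.4), the additional term is
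$$\lambda^{2s-1}\iint|D_t\Theta|V_j\lesssim\lambda^{s-1}K^{1/2}\Big(\lambda^{2s}\iint q_j\Big)^{1/2}\lesssim\lambda^{s-1}K.$$
This is summable over $j\ge1$. Hence
$$\sum_{j\ge1}\lambda^{4s-1}\int_OV_j+\sum_{j\ge1}\lambda^{2s}\int_OV_j^2\lesssim K.$$

We have $1\le p\le2$ and $\sigma p=(4s-1)(2-p)+2s(p-1)$. So (2.2) and Hölder's inequality show that $g_j=\mathbf 1_OD^\sigma P_ju$ satisfies
$$\sum_{j\ge1}\|g_j\|_{L^p}^p\lesssim K.$$
The map $(g_j)\mapsto\sum\tilde P_jg_j$ is bounded from $\ell^p(L^p)$ to $L^p$. This is clear for $p=1$, follows from Plancherel's theorem for $p=2$, and holds in between by interpolation.

On $B_R\times(t_0,T)$, the rapid decay of the kernel of $\tilde P_j$ gives
$$D^\sigma P_ju=\tilde P_jg_j+O(\lambda^{-1}\|u(t)\|_2).$$
Finally, $\|D^\sigma P_{\le0}u\|_2\lesssim\|u\|_2$. Summing these pieces proves (b). ∎

## 5. Proof of Theorem 1

Let $K=1+\|u\|^2_{L^2_tH^1_x}+\|f\|_{L^1_tB^1_{1,1}}$.

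**Step 1: localization.** Cut $u$ off and correct the divergence with the Bogovskii operator on $B_4\setminus \overline{B_3}$ [G]. This gives a divergence-free field $U$, supported in $\overline{B_4}$, with $U=u$ on $B_3$ and $\|U(t)\|_{H^1}\lesssim\|u(t)\|_{H^1(B_4)}$. In this section $A_j$, $q_j$, $M$ and $D_t$ refer to $U$.

To avoid the pressure we cut off the vorticity, as in [CLM, VY]. Let $(\operatorname{curl}g)_{ab}=\partial_bg_a-\partial_ag_b$. Then $\operatorname{div}\operatorname{curl}g=\Delta g-\nabla\operatorname{div}g$, so
$$\Pi S_jg=-(\lambda|\xi|)^{-2}S_j\operatorname{div}\operatorname{curl}g.$$
Fix $\zeta\in C_c^\infty(B_3)$ equal to $1$ on $B_{5/2}$. For $j\ge1$ define
$$S_j^\zeta g=-(\lambda|\xi|)^{-2}S_j\operatorname{div}(\zeta\operatorname{curl}g).$$
The expression $(1-\zeta)\operatorname{curl}\partial^\alpha g$ is a sum of derivatives, of order at most $|\alpha|+1$, of functions that are $O(|g|)$ and vanish on $B_{5/2}$. Since $m=d+6$, (2.1) gives
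$$\|(S_j^\zeta-\Pi S_j)\partial^\alpha g(x)\|_{-m}\lesssim\lambda^{|\alpha|-6}\|g\|_1\qquad(x\in B_2).\tag{5.1}$$

Put $F=S_j^\zeta U$. The curl of $\partial_tU-\Delta U+\operatorname{div}(U\otimes U)-f$ vanishes on $B_3$. Therefore
$$\partial_tF=S_j^\zeta\big(\Delta U-\operatorname{div}(U\otimes U)+f\big),$$
and in particular $F\in W^{1,1}_tC^1_x$.

On $Q_2$, replace $S_j^\zeta$ by $\Pi S_j$ on the right-hand side, apply Lemma 2.3, and then replace $S_jU$ by $F$. Both replacements are controlled by (5.1); recall that $\nabla_x$ acts as multiplication by $i\lambda\xi$. We find that (3.2) holds on $Q_2$, with
$$\|R\|_*\lesssim\lambda q_j+w_j*|\tilde P_jf|+\lambda^{-4}e,\qquad\|F-S_jU\|_{-m}\lesssim\lambda^{-6}\|U(t)\|_1,\tag{5.2}$$
where
$$e=\|U(t)\|_1(1+|U|+M)+\|U(t)\|_2^2+\|f(t)\|_1,\qquad\int_{Q_2}e\lesssim K.$$

Write $V_j,W_j,H_j$ for the quantities of Lemma 3.1 associated with this $F$. By (3.4), (3.5), (2.4), (5.2) and Lemma 2.2,
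$$D_tH_j+c\lambda^3V_j\le C\varepsilon\lambda^3W_j+G_j\quad\text{on }Q_2,\qquad\sum_{j\ge1}\int_{Q_2}G_j\le C_\varepsilon K,\tag{5.3}$$
for some functions $G_j\ge0$.

**Step 2: the cutoff.** Take a smooth $0\le\theta\le1$ that equals $1$ on $Q_1$ and vanishes near the lateral and bottom boundary of $Q_2$. Extend it by zero and put $\Theta=\theta^4$. Since $H_j\ge0$ and $\operatorname{div}U=0$,
$$\iint\Theta\,D_tH_j\ge-\iint H_j|D_t\Theta|\ge-C\iint\theta^3(1+|U|)H_j.$$
Where $1+|U|\le\varepsilon\lambda^2\theta$, we use $H_j\le\lambda V_j$. There the last integrand is at most $\varepsilon\lambda^3\Theta V_j$. Elsewhere we use $H_j\le\lambda^2$, together with
$$\sum_j\theta^3(1+|U|)\,\lambda^2\,\mathbf 1_{\{\varepsilon\lambda^2\theta<1+|U|\}}\lesssim\varepsilon^{-1}\theta^2(1+|U|)^2.$$
So (5.3) gives
$$\lambda^3\iint\Theta V_j\le C\varepsilon\lambda^3\iint\Theta W_j+\beta_j,\qquad\sum_{j\ge1}\beta_j\le C_\varepsilon K.\tag{5.4}$$

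**Step 3: absorption.** For $j\ge0$ let
$$a_j=\lambda^3\iint\Theta\,\|S_jU\|_*.$$
By (2.1), $a_j\lesssim8^jK$.

Since $\theta$ is Lipschitz and $m>d+4$, we have $w_j*\Theta\lesssim\Theta+\lambda^{-4}$. Hence (2.3) and (5.2) give, for $j\ge1$,
$$\lambda^3\iint\Theta W_j\lesssim a_{j-1}+a_j+a_{j+1}+\lambda^{-1}K.$$
By (5.2) and (5.4),
$$a_j\le C\varepsilon(a_{j-1}+a_j+a_{j+1})+\beta_j+C\lambda^{-1}K\qquad(j\ge1),$$
with $C$ independent of $\varepsilon$. Fix $\varepsilon$ with $C\varepsilon\le1/66$. Apply Lemma 3.2, with $\beta_0=a_0$ and $a_j=\beta_j=0$ for $j<0$. It gives
$$\sum_{j\ge0}a_j\lesssim K.$$

**Step 4: conclusion.** By (2.2), $\sum_{j\ge1}\int_{Q_1}|\nabla^3P_jU|\lesssim K$. Also $\|\nabla^3P_{\le0}U\|_1\lesssim\|U\|_1$. Hence $\nabla^3u\in L^1(Q_1)$, with norm $O(K)$.

For a.e. $t$, the Gagliardo–Nirenberg inequality on $B_1$ gives
$$\|\nabla^2u\|_{4/3}^{4/3}\lesssim\|\nabla^3u\|_1^{2/3}\|\nabla u\|_2^{2/3}+\|\nabla u\|_2^{4/3}\lesssim\|\nabla^3u\|_1+\|\nabla u\|_2^2+1.$$
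Integrating in time completes the proof. ∎

## 6. Proof of Theorem 3

Here $d=3$, $s=1$, $\omega=\nabla\times u$ and $p=19/10$. Fix an even $\varphi\in C_c^\infty(B_1)$ with $\varphi\ge0$ and $\int\varphi=1$.

We call a solution *locally suitable* if it satisfies the local energy inequality and if, on bounded sets, $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$ and $\mathsf p\in L^{3/2}$. We follow the blow-up scheme of [V, VY], and use two published results.

**Theorem A** (the Local Theorem of [VY], with $p_1=q_1=19/10$, $p_2=5/2$, $q_2=5/3$). *There is $\eta_1>0$ with the following property. Let $u$ be locally suitable on $\mathbb R^3\times(-4,0)$, with $\int u(t)\varphi=0$ for a.e. $t$ and*
$$\|\nabla u\|_{L^p(Q_2)}+\|\omega\|_{L^{5/2}_tL^{5/3}_x(Q_2)}\le\eta_1.$$
*Then $|\nabla^n\omega|\le C_n$ on $Q_{8^{-n-2}}$ for all $n\ge0$.*

Next let $u$ be as in Theorem 3, and let $g$ be the spatial Hardy–Littlewood maximal function of $|\nabla u|$. Put $\varphi_r=r^{-3}\varphi(\cdot/r)$. For $9r^2<t$, let $X$ solve $\dot X(\tau)=(u*\varphi_r)(X(\tau),\tau)$ with $X(t)=x$, and set
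$$\mathcal C_r(x,t)=\{(z,\tau):|\tau-t|<9r^2,\ |z-X(\tau)|<3r\}.$$
Write $(h)_r$ for the average of a function $h$ over $\mathcal C_r(x,t)$.

**Theorem B** ([Y1], with mollifier $\varphi_{1/3}$ and radius $3r$). *For a sufficiently small $\eta_0>0$, the operator*
$$\mathcal M_{\mathcal Q}h(x,t)=\sup\{(|h|)_r:\ 9r^2<t,\ r^2(g)_r<\eta_0\}$$
*is bounded on $L^q(\mathbb R^3\times(0,\infty))$ for each $q>1$, with norm independent of $u$.*

In [VY], the vorticity hypothesis of Theorem A is verified using $\iint|\nabla u|^2$. This causes the Lorentz-space loss, because $\mathcal M_{\mathcal Q}$ is only of weak type on $L^1$. The following proposition uses only a subquadratic norm.

**Proposition 6.1.** *Let $u$ be locally suitable on $\mathbb R^3\times(-9,0)$, with $\int u(t)\varphi=0$ for a.e. $t$ and $\eta:=\|\nabla u\|_{L^p(Q_3)}\le1$. Then*
$$\|\omega\|_{L^2(Q_2)}+\|\omega\|_{L^\infty_tL^1_x(Q_2)}\lesssim\eta.$$
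*By interpolation, $\|\omega\|_{L^{5/2}_tL^{5/3}_x(Q_2)}\lesssim\eta$.*

*Proof.* Let $a(t)=\|u(t)\|_{L^5(B_3)}$. Since $3p/(3-p)>5$, the Poincaré–Sobolev inequality gives $\|a\|_{L^p(-9,0)}\lesssim\eta$.

**Step 1: removing the potential part.** We use Wolf's local pressure projection [W]. For $5/2\le R\le3$ and a field $k$ on $B_R$, solve
$$-\Delta w+\nabla\pi=k,\qquad\operatorname{div}w=0,\qquad w|_{\partial B_R}=0,\qquad\int_{B_R}\pi=0,$$
and set $E_Rk=\nabla\pi$. Then $E_R$ fixes gradients. By the Stokes estimates [G, Ch. IV], it is bounded on $L^q$ and on $H^1$, and $\|\pi\|_q\lesssim\|k\|_{W^{-1,q}}$, for $1<q<\infty$ and uniformly in $R$.

Put $h=E_Ru$ and $v=v_R=u-h$. Then $h$ is the gradient of a harmonic function, and $\|h\|_5+\|v\|_5\lesssim a$. We also have
$$\|v_R\|_{H^1(B_R)}\lesssim\|\omega\|_{L^2(B_R)},\qquad\|v_r\|_{L^2(B_r)}\lesssim\|v_R\|_{L^2(B_r)}\quad(r<R).\tag{6.1}$$
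For the first bound, note that $v_R=(I-E_R)\mathbb P_Ru$, where $\mathbb P_R$ is the Helmholtz projection of the ball, and that $\|\mathbb P_Ru\|_{H^1}\lesssim\|\omega\|_2$. For the second, note that $v_r=(I-E_r)v_R$.

The term $h\cdot\nabla h$ is a gradient. So applying $I-E_R$ to the equation gives
$$\partial_tv+u\cdot\nabla v+v\cdot\nabla h+\nabla(\pi_1+\pi_2)=\Delta v,$$
where $\nabla\pi_1=E_R\Delta v$ and $\nabla\pi_2=-E_R\operatorname{div}(u\otimes u-h\otimes h)$. Thus
$$\|\pi_1\|_2\lesssim\|\nabla v\|_2,\qquad\|\pi_2\|_{5/3}\lesssim a\|v\|_{5/2}.$$

The field $\partial_th=E_R\partial_tu$ is harmonic and lies in $L^{3/2}_tW^{-1,3/2}_x$. Hence $h\in W^{1,3/2}_tC^\infty_{\rm loc}$, and $h$ times a cutoff is an admissible test function. Adding the resulting exact balances for $-u\cdot h$ and $|h|^2/2$ to the local energy inequality gives
$$(\partial_t-\Delta)\frac{|v|^2}2+\operatorname{div}\Big(u\frac{|v|^2}2+(\pi_1+\pi_2)v\Big)+v\otimes v:\nabla h+|\nabla v|^2\le0.\tag{6.2}$$

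**Step 2: the $L^2$ bound.** Define the bounded function
$$Y(R)=\operatorname*{ess\,sup}_{-R^2<t<0}\|v_R(t)\|_{L^2(B_R)}^2+\int_{Q_R}|\omega|^2.$$
Let $5/2\le r<R\le3$. Test (6.2) with a cutoff that equals $1$ on $Q_r$ and is supported in $B_{(r+R)/2}\times(-R^2,0]$. On its support, $|\nabla h|\lesssim(R-r)^{-2}a$. With (6.1), and with norms taken over $B_R$, we get
$$Y(r)\lesssim(R-r)^{-2}\int_{-R^2}^0\big(\|v\|_2\|v\|_{H^1}+a\|v\|_{5/2}^2\big)\,dt.$$
By Sobolev interpolation and $\|v\|_2\lesssim a$,
$$\|v\|_2\|v\|_{H^1}\lesssim a^{1/5}\|v\|_2^{4/5}\|v\|_{H^1},$$
$$a\|v\|_{5/2}^2\lesssim a\|v\|_2^{7/5}\|v\|_{H^1}^{3/5}\lesssim a^{6/5}\|v\|_2^{6/5}\|v\|_{H^1}^{3/5}.$$
Hölder's inequality in time requires only $a\in L^{12/7}$, and $12/7<p$. Therefore
$$Y(r)\le C(R-r)^{-2}\eta^{1/5}Y(R)^{9/10}\le\tfrac12Y(R)+C(R-r)^{-20}\eta^2.$$
The standard iteration over radii, used in a similar way in [GP], gives $Y(5/2)\lesssim\eta^2$.

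**Step 3: the $L^1$ bound.** As in [C, L], we use
$$\partial_t|\omega|+\operatorname{div}(u|\omega|)-\Delta|\omega|\le|\nabla u||\omega|.\tag{6.3}$$
To justify (6.3), mollify the vorticity equation in $x$. The transport commutator tends to zero in $L^1_{\rm loc}$ by the DiPerna–Lions lemma [DL], since $\nabla u,\omega\in L^2_{\rm loc}$. Apply the chain rule to the convex function $(|\cdot|^2+\delta^2)^{1/2}$, and pass to the limit.

Now fix $R=5/2$. By Step 2, $\|v\|_{L^2_tH^1_x}\lesssim\eta$. Also $|h|+|\nabla h|\lesssim a$ on $B_{9/4}$. Let $\theta$ be a cutoff equal to $1$ on $Q_2$ and supported in $B_{9/4}\times(-R^2,0]$. Put
$$Z=\operatorname*{ess\,sup}_t\int|\omega|\theta^2.$$
Testing (6.3) with $\theta^2$ shows that $Z$ is finite and that
$$Z\lesssim\int_{Q_R}|\omega|(1+|v|+|\nabla v|)+\int a(t)\int|\omega|\theta\,dx\,dt\lesssim\eta+Z^{1/2}\eta^{3/2}.$$
In the last step we used $\int|\omega|\theta\le Z^{1/2}\|\omega\|_{L^1(B_R)}^{1/2}$. Hence $Z\lesssim\eta$. ∎

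*Proof of Theorem 3.* For given $(x,t)$, let $I(r)=r^2\big((g^p)_r\big)^{1/p}$. This is continuous in $r$. The mollified flow preserves measure, so $\|I(r)\|_{L^2_{x,t}}\le r^2\|g\|_{L^2}$. Consequently $I(2^{-k})\to0$ for a.e. $(x,t)$.

Fix such a point and a small constant $\kappa<\eta_0$. If $I(\sqrt t/4)\le\kappa$, put $r=\sqrt t/4$. Otherwise choose $r<\sqrt t/4$ with $I(r)=\kappa$. In both cases $r^2(g)_r\le I(r)\le\kappa$, and
$$r^{-2}\lesssim t^{-1}+\big(\mathcal M_{\mathcal Q}(g^p)(x,t)\big)^{1/p}.$$

By the equation, $\dot X$ is Lipschitz. So the Galilean transform
$$\tilde u(y,\tau)=r\Big(u\big(X(t+r^2\tau)+ry,\ t+r^2\tau\big)-\dot X(t+r^2\tau)\Big)$$
is locally suitable. It satisfies $\int\tilde u\varphi=0$ and $\|\nabla\tilde u\|_{L^p(Q_3)}\lesssim\kappa$. For small $\kappa$, Proposition 6.1 and Theorem A apply. By weak continuity, the resulting bounds also hold at $\tau=0$. Thus
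$$|\nabla^k\omega(\cdot,t)|\le C_kr^{-k-2}\quad\text{on }B(x,8^{-n-2}r),\qquad k\le n.$$
Interior estimates for $-\Delta\nabla u=\nabla(\nabla\times\omega)$ now give
$$|\nabla^nu(x,t)|\lesssim r^{-n-1}+r^{1-n}g(x,t)\lesssim\big(r^{-1}+g(x,t)^{1/2}\big)^{n+1}.$$

Take $\Phi^2=g+(\mathcal M_{\mathcal Q}(g^p))^{1/p}$. Theorem B with $q=2/p>1$ gives $\iint\Phi^4\lesssim\iint g^2\lesssim\iint|\nabla u|^2$. ∎

## 7. Proof of Theorem 4

We iterate a bound on the energy above frequency $2^k$. Let
$$E_k=\langle(I-P_{\le k})u,u\rangle,\qquad N_k=\sum_{l\le k}2^{l(1+d/2)}E_{l-1}^{1/2}.$$
The sequence $E_k$ is nonincreasing in $k$, and $\|P_lu\|_2^2\le E_{l-1}$. By Bernstein's inequality, $\|\nabla P_{\le l}u\|_\infty\lesssim N_k$ for $l\le k$. This holds on $\mathbb R^d$, and on tori of any size with a uniform constant.

**The flux.** The following estimate is of the type found in [CET, CCFS]. Write $P=P_{\le k}$, $v=P_{\le k-2}u$ and $w=u-v$. Then
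$$Pv=v,\qquad P(v\cdot\nabla v)=v\cdot\nabla v,\qquad\|w\|_2^2\le E_{k-2}.$$
Expand $\langle u\cdot\nabla u,Pu\rangle$. By incompressibility,
$$\langle v\cdot\nabla v,v\rangle=\langle w\cdot\nabla v,v\rangle=0,\qquad\langle v\cdot\nabla v,w\rangle+\langle v\cdot\nabla w,v\rangle=0.$$
What remains is
$$\langle u\cdot\nabla u,Pu\rangle=\tfrac12\langle[P,v\cdot\nabla]w,w\rangle+\langle w\cdot\nabla v,Pw\rangle-\langle w\otimes w,\nabla Pu\rangle.$$
If $\mathcal K$ is the kernel of $P$, the commutator has kernel $(v(y)-v(x))\cdot\nabla\mathcal K(x-y)$. So its norm on $L^2$ is $O(\|\nabla v\|_\infty)$, and the flux is $O(N_kE_{k-2})$.

Subtract the exact balance for $\langle Pu,u\rangle$ from the energy inequality. In the sense of distributions, we obtain
$$E_k'+4^{sk}E_k\le CN_kE_{k-2}.\tag{7.1}$$

**The iteration.** Suppose first that $\|u_0\|_2\le\delta$, where $\delta$ will be chosen small. Put
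$$\gamma=\frac d2+2,\qquad t_0=0,\qquad t_k=t_{k-1}+4^{-sk}\log(2\cdot4^\gamma).$$
Then $t_\infty=\lim t_k$ is finite. We claim that, for each $k\ge0$,
$$E_l(t)\le\delta^2\min(1,4^{-\gamma l})\qquad\text{for all }l\le k\text{ and a.e. }t>t_k.\tag{7.2}$$
For $k=0$ this is the energy inequality.

Assume (7.2) for $k-1$. Then, for a.e. $t>t_{k-1}$, we have $N_k\lesssim\delta$ and $E_k\le E_{k-1}\le\delta^24^{-\gamma(k-1)}$. So (7.1) gives
$$E_k(t)\le e^{-4^{sk}(t-t_{k-1})}\delta^24^{-\gamma(k-1)}+C\delta^34^{-\gamma(k-2)}.$$
Choose $\delta$ with $C4^{2\gamma}\delta\le1/2$. For $t>t_k$ the right-hand side is at most $\delta^24^{-\gamma k}$. This proves (7.2).

For $t>t_\infty$ we now have $\sup_kN_k\lesssim\delta$. Suppose that $E_k=O(4^{-\mu k})$ uniformly for $t>\tau\ge t_\infty$. Then (7.1) gives $E_k=O(4^{-(\mu+s)k})$ uniformly for $t>\tau'$, for any $\tau'>\tau$. Hence $u\in L^\infty_{\rm loc}(t_\infty,\infty;H^n)$ for all $n$. The equation then gives smoothness in time.

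For general data, consider $L^{2s-1}u(Lx,L^{2s}t)$. Its initial $L^2$ norm is $L^{-(d+2-4s)/2}\|u_0\|_2$. Choose $L$ so that this equals $\delta$. Then $u$ is smooth for $t>L^{2s}t_\infty$, which is the stated time. ∎
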